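\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fj{\mathfrak{j}}
\def\fp{\mathfrak{p}}
\def\fu{\mathfrak{u}}
\def\fz{\mathfrak{z}}
\def\vol{\operatorname{vol}}
\def\Ent{\operatorname{Ent}}

\begin{document}

\title{The Growth Gap for Discrete Subgroups of Higher Rank Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the growth indicator $\psi_\Gamma$ of a discrete subgroup $\Gamma$ of a simple Lie group $G$ of real rank at least two. If $\Gamma$ is not a lattice, we show that $\psi_\Gamma$ is bounded by an explicit piecewise linear function, which is determined by the proper subalgebras containing a Cartan subspace. The bound is attained in every direction fixed by the opposition involution. As a consequence we find, for every such $G$, the largest critical exponent of a discrete subgroup of infinite covolume, and the smallest bottom of the spectrum of a locally symmetric manifold of infinite volume. This gives the optimal constants in the gap theorems of Leuzinger and Quint. For the split group of type $E_8$ the gap is nearly twice what can be obtained from a bound valid for all unitary representations.
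\end{abstract}

\maketitle

\section{Introduction}

The critical exponent of a discrete group of isometries of a symmetric space is the exponential growth rate of its orbits. It is largest for lattices. In real hyperbolic space there are groups of infinite covolume whose exponents come arbitrarily close to that of a lattice. Corlette \cite{Co} discovered that this fails in quaternionic hyperbolic space: for $n\ge2$, a discrete subgroup of $Sp(n,1)$ is either a lattice, with exponent $4n+2$, or has exponent at most $4n$.

Now let $G$ be a simple Lie group of real rank at least two. The growth of a discrete subgroup $\Gamma$ then depends on a direction in the Weyl chamber, and it is recorded by the growth indicator $\psi_\Gamma$ of Quint \cite{Q1}. For a lattice this function is $2\rho$, the sum of the positive roots. Leuzinger \cite{Le} and Quint \cite{Q2} proved that once again there is a gap. If $\Gamma$ is not a lattice, Quint's theorem states that $\psi_\Gamma\le 2\rho-\Theta$, where $\Theta$ is half the sum of a maximal strongly orthogonal system of roots. It is deduced from the estimates of Oh \cite{O} for matrix coefficients of unitary representations.

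It is natural to ask for the true size of this gap, that is, how fast a discrete group can grow without being a lattice. The obvious candidates are the lattices of large proper subgroups of $G$. But there is no classification of discrete subgroups of infinite covolume, and Fr\k{a}czyk and Oh \cite{F-O} have found Zariski dense subgroups of $SO(n,2)$ which grow almost as fast as the lattices of $SO(n,1)$. Nor can the question be decided by sharpening Oh's estimates. For example, the split group $E_8$ has a spherical unitary representation with parameter $\rho-\omega_4$ (see \cite{L-S}), so no estimate for general unitary representations can give more than $\psi_\Gamma\le2\rho-\omega_4$. We shall see that the correct bound for this group is $2\rho-2\omega_4+\frac12\alpha_4$.

In this paper we determine the gap for every $G$. Let $\fa$ be a Cartan subspace of the Lie algebra $\fg$. For $v\in\fa$, let $\Psi(v)$ be the maximum, over all proper subalgebras $\fh$ containing $\fa$, of half the sum of the absolute values of the eigenvalues of $\operatorname{ad}v$ on $\fh$. In Theorem~\ref{th1} we prove that $\psi_\Gamma\le\Psi$ for every discrete subgroup which is not a lattice. No assumption such as finite generation or Zariski density is made. In Theorem~\ref{th2} we show that the value $\Psi(v)$ is attained whenever $v$ is conjugate to $-v$ under the Weyl group. This covers all directions unless the restricted root system is of type $A_n$, $D_{2n+1}$ or $E_6$; for those types we do not claim sharpness in the remaining directions. In all types it is enough to give the exact maximum of the critical exponent and the exact minimum of the bottom of the spectrum (Theorem~\ref{th3}).

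The proof rests on the high entropy method of Einsiedler and Katok \cite{E-K1,E-K2}. This method was brought to infinite volume by Fr\k{a}czyk and Lee \cite{F-L}, who treated groups with a finite Bowen--Margulis--Sullivan measure. A general $\Gamma$ has no such measure. We construct instead a measure on a compactification of $G/\Gamma$, and we keep track of the growth by means of a Furstenberg entropy, which survives even if all of the mass escapes to infinity. Two other ideas should be credited. Gaps for the Furstenberg entropy of stationary $G$-spaces are due to Nevo and Zimmer \cite{N-Z}, and averaging over a split torus while retaining a semicontinuous invariant is a device of Brown, Fisher and Hurtado \cite{B-F-H}. The functions whose maximum is $\Psi$ are those used by Benoist and Kobayashi \cite{B-K} for algebraic homogeneous spaces.

\section{Definition and Properties of the Growth Indicator}\label{def}

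Let $G$ be a connected linear Lie group whose Lie algebra $\fg$ is simple and of real rank at least two. Complex groups are allowed, and are regarded as real groups. Fix a Cartan decomposition $G=K\exp(\fa^+)K$, with Cartan projection $\kappa:G\to\fa^+$, and let $A=\exp\fa$. Denote by $\Sigma$ the set of restricted roots, by $\fg_\beta$ the root spaces, by $W$ the Weyl group, and by $\rho$ half the sum of the positive roots counted with multiplicity. We fix a $W$-invariant inner product on $\fa$ and use it to identify $\fa$ with its dual. Recall that
\begin{equation}\label{lip}
\|\kappa(g_1gg_2)-\kappa(g)\|\le\|\kappa(g_1)\|+\|\kappa(g_2)\|,
\end{equation}
and that the image of Haar measure under $\kappa$ has density $O(e^{2\rho})$. Let $B_r$ be the set of $g$ with $\|\kappa(g)\|\le r$. Its volume is $e^{O(r)}$ for $r\ge1$.

Let $\Gamma$ be a discrete subgroup of $G$. For an open cone $\mathcal C\subset\fa$, let $\delta_{\mathcal C}$ be the abscissa of convergence of
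$$\sum_{\gamma\in\Gamma,\ \kappa(\gamma)\in\mathcal C}e^{-s\|\kappa(\gamma)\|}.$$
The critical exponent $\delta_\Gamma$ is the case $\mathcal C=\fa$. The growth indicator is defined for $0\ne v\in\fa^+$ by $\psi_\Gamma(v)=\|v\|\inf_{\mathcal C\ni v}\delta_{\mathcal C}$. Its values lie in $[0,\infty)\cup\{-\infty\}$, and by compactness of the unit sphere we have $\delta_\Gamma=\max_{\|v\|=1}\psi_\Gamma(v)$.

If $\fh$ is a subalgebra of $\fg$ containing $\fa$, and $v\in\fa$, set
$$\Psi_\fh(v)=\frac12\sum_{\beta\in\Sigma}\dim(\fh\cap\fg_\beta)\,|\beta(v)|,
\qquad\qquad \Psi(v)=\max_{\fa\subset\fh\subsetneq\fg}\Psi_\fh(v).$$
Only finitely many functions $\Psi_\fh$ occur, and $\Psi_\fg=2\rho$ on $\fa^+$.

The function $\Psi$ may be described more concretely. By a reductive subgroup we shall mean a subgroup of finite index in the points of a reductive algebraic subgroup. If such a subgroup $H$ contains $A$, let $\rho_H$ be half the sum of a system of positive roots of $H$, with multiplicities, and let $\rho_H^+$ be the dominant element of $W\rho_H$.

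\begin{proposition}\label{propPsi}
On $\fa^+$ the function $\Psi$ is the maximum of the linear forms $\rho+\rho_L^+$ and $2\rho_H^+$. Here $L$ runs over the Levi parts of the standard maximal parabolic subgroups, and $H$ runs over the proper connected reductive subgroups containing $A$.
\end{proposition}

\begin{proof}
It is enough to consider maximal proper subalgebras $\fh\supset\fa$. Such a subalgebra is its own normalizer, so it is algebraic. By Borel and Tits \cite{B-T}, an algebraic subgroup with nontrivial unipotent radical lies in a proper parabolic subgroup. Hence $\fh$ is reductive or parabolic. In the first case the maximum of $\Psi_\fh$ on $Wv$ is $2\rho_H^+(v)$. In the second case, if $\mathfrak l$ is the Levi part, then $\Psi_\fh=\frac12\Psi_\fg+\frac12\Psi_{\mathfrak l}$, and the maximum is $(\rho+\rho_L^+)(v)$. Both families of subalgebras are stable under the normalizer of $\fa$, and the result follows.
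\end{proof}

We end this section by expressing the growth in terms of orbits on $X=G/\Gamma$, which we equip with the measure induced by Haar measure. Fix a unit vector $v\in\fa^+$ with $\psi_\Gamma(v)\ge0$, and write
$$a=\exp v,\qquad\qquad \xi=2\rho(v)-\psi_\Gamma(v).$$

\begin{lemma}\label{lemreturn}
There is a sequence of integers $n\to\infty$, and there are numbers $r_n=o(n)$, such that the sets $E_n=B_{r_n}\Gamma/\Gamma$ satisfy
$$\vol(E_n\cap a^{-n}E_n)\ge e^{-n\xi-o(n)}.$$
\end{lemma}

\begin{proof}
Apply the definition of $\psi_\Gamma(v)$ to a sequence of cones shrinking to the ray through $v$. We find integers $n\to\infty$ and numbers $r=o(n)$ such that the number $N_n$ of $\gamma\in\Gamma$ with $\|\kappa(\gamma)-nv\|\le r$ is at least $e^{n\psi_\Gamma(v)-o(n)}$. Let $D$ be the set of $g$ with $\|\kappa(g)-nv\|\le r+2$. Then $\vol D\le e^{2n\rho(v)+o(n)}$.

Let $\Omega\subset B_1$ be a neighborhood of the identity which injects into $X$, and let $\overline\Omega$ be its image. By \eqref{lip},
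$$\int_D\vol(\overline\Omega\cap g^{-1}\overline\Omega)\,dg
=\sum_{\gamma\in\Gamma}\int_\Omega\int_D1_\Omega(gx\gamma^{-1})\,dg\,dx\ge(\vol\Omega)^2N_n.$$
Hence $\vol(\overline\Omega\cap g^{-1}\overline\Omega)\ge e^{-n\xi-o(n)}$ for some $g\in D$. Write $g=g'a^nk$ with $g'\in B_{r+2}$ and $k\in K$. If $r_n=r+3$, then $k(\overline\Omega\cap g^{-1}\overline\Omega)$ is contained in $E_n\cap a^{-n}E_n$.
\end{proof}

\section{The Limit Construction}\label{limit}

Let $\fu$ be the sum of the $\fg_\beta$ with $\beta(v)>0$, and let $U=\exp\fu$. Fix a probability measure $\sigma$ on $U$ with a bounded, compactly supported density. Let $\tau$ be the law of the convergent product
$$(a^{-1}u_1a)(a^{-2}u_2a^2)(a^{-3}u_3a^3)\cdots,$$
where the $u_i$ are independent with law $\sigma$. Then $\tau$ also has a bounded, compactly supported density. We write convolutions as products, and we set $\tau_k=a^k\tau a^{-k}$. Thus $\sigma\tau=\tau_1$.

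Let $D(\cdot\,\|\,\cdot)$ denote the relative entropy of two probability measures. For a probability measure $m$ on a space on which $U$ acts, define
\begin{equation}\label{defI}
I_v(m)=\int_U D(u\tau m\,\|\,\tau_1m)\,d\sigma(u).
\end{equation}
This is the amount of information about $u$ that is contained in a sample from $u\tau m$. If $m$ is invariant under $a$, it is the Furstenberg entropy of the measure $\tau m$, which is stationary for $a^{-1}\sigma$. We define $I_{-v}$ in the same way, using $a^{-1}$ and the opposite group of $U$.

Relative entropy is jointly convex, does not increase under measurable maps, and on a compact metrizable space is jointly lower semicontinuous in the weak topology. Therefore $I_v$ is convex, does not increase under $U$-equivariant maps, and by Fatou's lemma is lower semicontinuous on such a space.

Suppose that the space carries a $U$-invariant Radon measure, and that $m$ has a bounded, compactly supported density $f$ with respect to it. Let $\Ent(m)=-\int f\log f$. Expanding the logarithm in \eqref{defI} and using $\Ent(u\tau m)=\Ent(\tau m)$, we obtain
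\begin{equation}\label{IEnt}
I_v(m)=\Ent(\tau_1m)-\Ent(\tau m).
\end{equation}
We also recall that $\Ent(m)$ is at most the logarithm of the volume of the support of $m$, and that it does not decrease under convolution.

\begin{proposition}\label{proplimit}
Suppose that $\Gamma$ is not a lattice. Then there is a compact metrizable space $Y$ with a continuous action of $G$, such that $Y$ has no $G$-invariant probability measure and every unipotent subgroup acts freely on $Y$. Moreover, $Y$ may be chosen so that it carries an $A$-invariant ergodic probability measure $m$ with
\begin{equation}\label{Ibound}
I_v(m)+I_{-v}(m)\le2\xi.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the algebra of bounded functions $\phi$ on $X$ for which $g\mapsto g\phi$ is continuous in the supremum norm. By Eymard \cite{Ey}, there is a $G$-invariant mean on $\mathcal B$ if and only if $L^2(X)$ has almost invariant vectors. Since $G$ has property (T) and $X$ has infinite volume, there is no such mean. The set of means is compact, so there are finitely many $\phi_i\in\mathcal B$ and $g_i\in G$ such that no mean vanishes on all of the functions $g_i\phi_i-\phi_i$.

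The translates of the $\phi_i$ generate a separable unital $C^*$-subalgebra of $\mathcal B$. Let $Y'$ be its spectrum. This is a compact metrizable $G$-space, and there is a continuous equivariant map $X\to Y'$. A probability measure on $Y'$ extends to a mean on $\mathcal B$, so none of them is $G$-invariant.

With the notation of Lemma~\ref{lemreturn}, let $\nu_n$ be the normalized volume on $E_n\cap a^{-n}E_n$. Then $\Ent(\nu_n)\ge-n\xi-o(n)$. Let $A_n=A\cap B_{\sqrt n}$, and define
$$m_n=\frac1{n\vol A_n}\sum_{j=0}^{n-1}\int_{A_n}a^jb\,\nu_n\,db.$$
Fix $b\in A_n$ and write $\nu=b\nu_n$. Since $\tau_ka^j=a^j\tau_{k-j}$, and $G$ preserves the volume on $X$, identity \eqref{IEnt} gives a telescoping sum
$$\sum_{j=0}^{n-1}I_v(a^j\nu)=\sum_{j=0}^{n-1}\big(\Ent(\tau_{1-j}\nu)-\Ent(\tau_{-j}\nu)\big)
=\Ent(\tau_1\nu)-\Ent(\tau_{1-n}\nu).$$
The measure $\tau_1\nu$ is supported in $B_{o(n)}\Gamma/\Gamma$, so the first term on the right is at most $o(n)$. Also $\Ent(\tau_{1-n}\nu)\ge\Ent(\nu_n)$. These bounds are uniform in $b$, and by convexity we obtain $I_v(m_n)\le\xi+o(1)$.

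The measure $a^{n-1}\nu$ is supported in $B_{o(n)}\Gamma/\Gamma$ as well. Starting from it and reading the orbit backwards, the same computation gives $I_{-v}(m_n)\le\xi+o(1)$.

Let $m'$ be a weak limit point of the images of the $m_n$ in $Y'$. It is $A$-invariant because the $A_n$ form a F\o lner sequence, and it satisfies $I_{\pm v}(m')\le\xi$. Let $\Lambda$ be a cocompact lattice in $G$ (Borel \cite{B}), put $Y=Y'\times G/\Lambda$, and let $m$ be the product of $m'$ with the invariant probability measure on $G/\Lambda$. Then $I_{\pm v}(m)=I_{\pm v}(m')$. Since $\Lambda$ has no nontrivial unipotent elements, unipotent subgroups act freely on $Y$.

It remains to replace $m$ by an ergodic measure. Let $m=\int m^y\,dm(y)$ be its decomposition into $A$-ergodic components. The function $y\mapsto m^y$ is $a$-invariant. Hence almost everywhere it is a Borel function of the limit of the Birkhoff averages $\frac1k\sum_{j<k}\delta_{a^{-j}y}$. This limit is the same for $y$ and for $uy$, $u\in U$, because $a^{-j}ua^j\to1$. So we may take $y\mapsto m^y$ to be $U$-invariant. Then $u\tau m=\int u\tau m^y\,dm$ and $\tau_1m=\int\tau_1m^y\,dm$ are disintegrations over this map, with the same measure on the base. The chain rule for relative entropy gives $I_v(m)=\int I_v(m^y)\,dm(y)$. The same holds for $-v$, and so some ergodic component satisfies \eqref{Ibound}.
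\end{proof}

\section{The Leafwise Measures of the Limit}\label{leaf}

In this section $Y$ is as in Proposition~\ref{proplimit}, and $m$ is any $A$-invariant ergodic probability measure on $Y$. We shall show that $m$ is confined to the directions of a proper subalgebra. The arguments are those of Einsiedler and Katok \cite{E-K1,E-K2} and Lindenstrauss \cite{Li}. Since $Y$ is not a homogeneous space, we give the proofs.

We use the general theory of leafwise measures for free actions, for which see \cite{Li}, Sections 3 and 4, and \cite{E-L}, Section 6. For each connected unipotent subgroup $V$ it provides a Borel family of Radon measures $m_y^V$ on $V$, defined up to scalars. The conditional measure of $m$ on a bounded open piece of the orbit $Vy$ is proportional to the image of the restriction of $m^V_y$ under $g\mapsto gy$. We normalize $m_y^V$ to give mass one to the unit ball. The following properties hold.
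\begin{enumerate}
\item[(a)] There is a conull set $Y_0$ such that for $y\in Y_0$ the support of $m^V_y$ contains $1$, and $m^V_y\propto m^V_{gy}\,g$ whenever $g\in V$ and $y,gy\in Y_0$.
\item[(b)] A Borel set is conull if and only if, for almost every $y$, it contains $gy$ for $m_y^V$-almost every $g$.
\item[(c)] If $V'\subset V$, then for almost every $y$ and $m^V_y$-almost every $g$, the conditional measure of $m^V_y$ on $V'g$ is proportional to $m^{V'}_{gy}\,g$.
\item[(d)] The measure $m$ is $V$-invariant if and only if $m^V_y$ is a Haar measure for almost every $y$. Hence, by (c), $m$ is invariant under $V'\subset V$ if and only if almost every $m^V_y$ is left $V'$-invariant.
\item[(e)] If $b\in A$ normalizes $V$, then $m^V_{by}\propto b\,m^V_yb^{-1}$ for almost every $y$.
\end{enumerate}

\begin{lemma}\label{lemprod}
Let $V=V_1\ltimes V_2$. Suppose that $b\in A$ centralizes $V_1$, and normalizes and contracts $V_2$. Then $m_y^V\propto m_y^{V_1}m_y^{V_2}$ for almost every $y$.
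\end{lemma}

\begin{proof}
By Lusin's theorem there are increasing compact sets $C_k$, of measure tending to one, on which $y\mapsto m_y^{V_1}$ is continuous and (a) holds for $V_1$. By (e) and the ergodic theorem, almost every $y$ has the following two properties. The function $m^{V_1}$ is constant on the orbit $b^jy$, $j\ge0$, and for all large $k$ this orbit visits $C_k$ with frequency greater than $\frac12$.

Suppose that $y$ and $gy$ are two such points, where $g=g_1g_2$ with $g_i\in V_i$. For some $k$, both $b^jy$ and $b^jgy=g_1(b^jg_2b^{-j})b^jy$ lie in $C_k$ for infinitely many $j$. Along a subsequence they converge to points $z$ and $g_1z$ of $C_k$. Hence
\begin{equation}\label{hopf}
m^{V_1}_y=m^{V_1}_z\propto m^{V_1}_{g_1z}\,g_1=m^{V_1}_{gy}\,g_1.
\end{equation}
By (b) and (c), the conditional measure of $m_y^V$ on almost every coset $V_1g_2$ is therefore proportional to $m_y^{V_1}g_2$. That is, $m^V_y=m_y^{V_1}\nu$ for a Radon measure $\nu$ on $V_2$. Applying (c) to $V_2$, we get $m^{V_2}_{gy}\,g\propto g_1\nu$ for almost every $g$. Together with (a) and \eqref{hopf} this gives
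$$m^V_{gy}\propto m_y^{V_1}\nu\,g^{-1}\propto m^{V_1}_{gy}m^{V_2}_{gy}.$$
The Lemma now follows from (b).
\end{proof}

For $\beta\in\Sigma$, let $U_\beta$ be the group whose roots are the positive multiples of $\beta$ in $\Sigma$. More generally, let $V$ be the unipotent group whose roots are those lying in a given convex cone, and suppose that some $v_0\in\fa$ is positive on all of them. Choose $w\in\fa$ so that nonproportional roots of $V$ have distinct slopes $\beta(w)/\beta(v_0)$. Let $U_{\beta_1},\dots,U_{\beta_k}$ be the groups $U_\beta$ in $V$, listed by increasing slope. If $s$ is the least slope, then $\exp(sv_0-w)$ centralizes $U_{\beta_1}$ and contracts the product of the others. By Lemma~\ref{lemprod} and induction, for almost every $y$ we have
\begin{equation}\label{product}
m_y^V\propto m_y^{\beta_1}m_y^{\beta_2}\cdots m_y^{\beta_k},\qquad\text{where } m_y^\beta=m_y^{U_\beta}.
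\end{equation}
Replacing $w$ by $-w$, we see that the order of the factors may be reversed.

\begin{lemma}\label{lemrec}
Let $V$ be as above. Let $S_y$ be a Borel family of closed subgroups of $V$ such that, for each $b\in A$, we have $S_{by}=bS_yb^{-1}$ almost everywhere. Then $S_y$ is almost everywhere equal to a single connected group, which is normalized by $A$.
\end{lemma}

\begin{proof}
The operator $\operatorname{Ad}b$ is diagonalizable with positive eigenvalues, so its recurrent points on a Grassmannian are fixed points. Hence the Lie algebra of $S_y$ is almost surely normalized by $A$, and by ergodicity it is constant. Let $S$ be the corresponding connected group. On the set where $S_y\ne S$, the distance $d(y)$ from $1$ to $S_y\setminus S$ is positive and finite. If $b$ contracts $V$, then $d(b^jy)\to0$. By Poincar\'e recurrence this set is null.
\end{proof}

By (e), the Lemma applies to the closed subgroup generated by the support of $m^\beta_y$. Denote the resulting subgroup of $U_\beta$ by $P_\beta$. Let $\fp$ be the sum of the Lie algebras of all the $P_\beta$. It is normalized by $\fa$, so it is the direct sum of the spaces $\fp_\gamma=\fp\cap\fg_\gamma$ with $\gamma\in\Sigma$. Let $\fj$ be the span of the brackets $[\fp_\alpha,\fp_\beta]$ with $\alpha$ and $\beta$ linearly independent, and let $\fj_\gamma=\fj\cap\fg_\gamma$.

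\begin{lemma}\label{lemcomm}
The measure $m$ is invariant under $\exp\fj_\gamma$ for every $\gamma\in\Sigma$, and $\fj\subset\fp$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be independent. Let $V$ be the group attached to the closed cone which they span, and let $V'$ be the group attached to its relative interior. Then $V'$ is normal in $V$, and $V/V'\cong U_\alpha\times U_\beta$. Write $\nu=m_y^{V'}$. Applying \eqref{product} to $V$ and to $V'$ in both orders, we obtain
$$m_y^\alpha\,\nu\,m_y^\beta=c\;m_y^\beta\,\nu\,m_y^\alpha$$
for some $c>0$. Disintegrate both sides over $U_\alpha\times U_\beta$. We get $g\nu h=c\,h\nu g$ for $m_y^\alpha\times m_y^\beta$-almost every $(g,h)$. Both sides of this identity depend continuously on $(g,h)$, so it holds on the whole support. The point $(1,1)$ gives $c=1$. The points $(g,1)$ and $(1,h)$ give $g\nu=\nu g$ and $h\nu=\nu h$. Hence $gh\nu=hg\nu$.

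Let $S$ be the stabilizer of $\nu$ for left translation by $V'$. By Lemma~\ref{lemrec} it is connected, normalized by $A$, and independent of $y$. By (d) it preserves $m$. We have just seen that the elements $g$ and $h$ normalize $S$ and commute modulo $S$. The same is then true of $P_\alpha$ and $P_\beta$, so $[\fp_\alpha,\fp_\beta]$ lies in the Lie algebra of $S$. This proves the first assertion. By (d), the measure $m^\gamma_y$ is now left invariant under $\exp\fj_\gamma$. Its support contains $1$, hence contains $\exp\fj_\gamma$, and so $\fj_\gamma\subset\fp_\gamma$.
\end{proof}

We can now prove the result of this section. It is here that we use the rank of $G$ in an essential way.

\begin{proposition}\label{propsub}
There is a proper subalgebra $\fh\supset\fa$ of $\fg$ such that $m^U_y$ is supported in $\exp(\fh\cap\fu)$ for almost every $y$. The same holds, with the same $\fh$, for the opposite group of $U$.
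\end{proposition}

\begin{proof}
Let $\fh$ be generated by $\fa$ and $\fp$. The statements about supports follow from \eqref{product}. Suppose that $\fh=\fg$. The subalgebra generated by $\fp$ is then a nonzero ideal, so $\fp$ generates $\fg$. Set $\fz=\sum_\gamma[\fj_\gamma,\fp_{-\gamma}]$. We claim that $\fj+\fz$ is stable under bracket with each $\fp_\delta$. We shall use the inclusion $\fj\subset\fp$ throughout.

Let $x\in\fp_\alpha$ and $x'\in\fp_\beta$ with $\alpha,\beta$ independent, let $\gamma=\alpha+\beta$, and let $z\in\fp_\delta$. Consider
\begin{equation}\label{jacobi}
[[x,x'],z]=[[x,z],x']+[x,[x',z]].
\end{equation}
If $\delta$ is independent of $\gamma$, the left side lies in $\fj$. If $\delta=-\gamma$, it lies in $\fz$. Otherwise $\delta=c\gamma$ with $c\ne-1$. Then $\delta$ is independent of both $\alpha$ and $\beta$, while $\alpha+\delta$ is independent of $\beta$, and $\beta+\delta$ is independent of $\alpha$. So the right side lies in $\fj$. Thus $[\fj,\fp_\delta]\subset\fj+\fz$.

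Next write $\mathfrak t_\alpha=[\fp_\alpha,\fp_{-\alpha}]$. By the Jacobi identity, $[\mathfrak t_\alpha,\fp_\delta]\subset\fj$ whenever $\delta$ is independent of $\alpha$. The space $\fz$ is spanned by the elements \eqref{jacobi} with $z\in\fp_{-\gamma}$. Such an element lies in $\mathfrak t_\gamma$, and it also lies in $\mathfrak t_\alpha+\mathfrak t_\beta$. Every root $\delta$ is independent either of $\gamma$ or of both $\alpha$ and $\beta$. Hence $[\fz,\fp_\delta]\subset\fj$, which proves the claim.

It follows that $\fj+\fz$ is an ideal of $\fg$. Suppose that it is zero. For each line in $\fa^*$, consider the subalgebra generated by the $\fp_\gamma$ with $\gamma$ on that line. These subalgebras commute with each other and generate $\fg$, so each is an ideal and one of them is $\fg$. This is impossible, since the rank is at least two. Therefore $\fj+\fz=\fg$. Since $\fz$ centralizes $\fa$, we have $\fj_\gamma=\fg_\gamma$ for every root $\gamma$. By Lemma~\ref{lemcomm} the measure $m$ is $G$-invariant, contrary to the choice of $Y$.
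\end{proof}

\section{The Upper Bound for the Growth Indicator}

Let us explain how the last two sections fit together. Proposition~\ref{proplimit} says that if $\Gamma$ grows quickly, then a point moved by a random element of $U$ reveals little about that element. Proposition~\ref{propsub} says that it reveals at least the coset of that element modulo $\exp(\fh\cap\fu)$. Comparing the two leads to the following result.

\begin{theorem}\label{th1}
Let $G$ be a connected simple linear Lie group of real rank at least two, and let $\Gamma$ be a discrete subgroup of $G$ which is not a lattice. Then for all nonzero $v\in\fa^+$ we have
$$\psi_\Gamma(v)\le\Psi(v)=\max_{\fa\subset\fh\subsetneq\fg}\ \frac12\sum_{\beta\in\Sigma}\dim(\fh\cap\fg_\beta)\,|\beta(v)|.$$
\end{theorem}

\begin{proof}
We may assume that $\|v\|=1$ and $\psi_\Gamma(v)\ge0$. Let $Y$ and $m$ be given by Proposition~\ref{proplimit}, let $\fh$ be given by Proposition~\ref{propsub}, and put $P=\exp(\fh\cap\fu)$. Choose a $\sigma$-compact conull set $Y_0$ on which (a) holds for $U$, and on which $m^U_y$ is supported in $P$. If $u\in U$ and $y,uy\in Y_0$, then (a) shows that $u$ is in the support of $m^U_y$. Hence $u\in P$. Therefore
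$$UY_0\longrightarrow U/P,\qquad uy\longmapsto uP,$$
is a well defined $U$-equivariant map. It is Borel, since its graph is $\sigma$-compact. It sends $m$ to the point mass $\epsilon$ at the identity coset, and so $I_v(m)\ge I_v(\epsilon)$.

The space $U/P$ has a $U$-invariant measure, and $\tau\epsilon$ has a bounded, compactly supported density with respect to it. This is all that was used in the derivation of \eqref{IEnt}, so $I_v(\epsilon)=\Ent(\tau_1\epsilon)-\Ent(\tau\epsilon)$. Now $a$ normalizes $P$, and $\tau_1\epsilon$ is the image of $\tau\epsilon$ under the induced map of $U/P$. This map has constant Jacobian $\det(\operatorname{Ad}a\,|\,\fu/(\fh\cap\fu))$, so it raises the entropy by the logarithm of that number. We deduce that
$$I_v(m)\ge\sum_{\beta(v)>0}\big(\dim\fg_\beta-\dim(\fh\cap\fg_\beta)\big)\,\beta(v).$$
Adding the corresponding inequality for $-v$ and using \eqref{Ibound}, we obtain
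$$2\big(2\rho(v)-\psi_\Gamma(v)\big)\ge I_v(m)+I_{-v}(m)\ge2\big(2\rho(v)-\Psi_\fh(v)\big).$$
Thus $\psi_\Gamma(v)\le\Psi_\fh(v)\le\Psi(v)$.
\end{proof}

\section{Some Volume Computations}

We now construct groups which attain the bound. They are lattices in closed subgroups of $G$, so we first reduce their growth to a volume. Fix a unit vector $v\in\fa^+$. For $R>0$ set
$$f_n(g)=\exp\big(-R\,\|\kappa(g)-nv\|\big).$$
This function is bi-$K$-invariant. By \eqref{lip}, it changes by a bounded factor when $g$ is multiplied on either side by an element of a fixed compact set. In this section implied constants may depend on $R$, but not on $n$.

\begin{lemma}\label{lemlattice}
Let $\Gamma$ be a lattice in a closed subgroup $H$ of $G$, and let $\theta>0$. If $\int_Hf_n\ge e^{n\theta-o(n)}$ for every large $R$, then $\psi_\Gamma(v)\ge\theta$.
\end{lemma}

\begin{proof}
Give $H/\Gamma$ volume one, and choose a compact set $\Omega\subset H$ whose image has volume at least $\frac34$. This image meets each of its translates in a set of volume at least $\frac12$. Hence $\sum_\gamma\int_\Omega1_\Omega(hx\gamma^{-1})\,dx\ge\frac12$ for all $h\in H$. Multiplying by $f_n(h)$ and integrating, we get $\sum_\gamma f_n(\gamma)\gg\int_Hf_n$.

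Given $\varepsilon>0$, take $R$ so large that the terms with $\|\kappa(\gamma)-nv\|>\varepsilon n$ contribute $O(1)$ to this sum. This is possible since $\Gamma\cap B_r$ has $e^{O(r)}$ elements. Then at least $e^{n\theta-o(n)}$ elements satisfy $\|\kappa(\gamma)-nv\|\le\varepsilon n$. As $\varepsilon$ is arbitrary, the Lemma follows.
\end{proof}

Suppose first that $H$ is a proper connected reductive subgroup containing $A$. It has a cocompact lattice $\Gamma$ by \cite{B}. Let $H^-$ be the unipotent subgroup of $H$ whose roots satisfy $\beta(v)<0$, and let $H^+$ be the opposite parabolic subgroup. Haar measure on the open cell $H^-H^+$ is a product measure. If $\Omega^\pm\subset H^\pm$ are bounded open sets, the volume of $\Omega^-a^n\Omega^+=a^n(a^{-n}\Omega^-a^n)\Omega^+$ is therefore a constant times $e^{n\Psi_\fh(v)}$. On this set $f_n\gg1$, so $\psi_\Gamma(v)\ge\Psi_\fh(v)$. Conjugation by an element of $K$ does not change $\psi_\Gamma$. Hence
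\begin{equation}\label{redlower}
\psi_\Gamma(v)\ge2\rho_H^+(v)\qquad\text{for all nonzero }v\in\fa^+.
\end{equation}

We turn to a standard maximal parabolic subgroup $Q$ with Levi part $L$. Let $N$ be the unipotent group of all positive roots, and let $\fa^L$ be the span of the coroots of $L$. The group $Q^1=\exp(\fa^L)N(K\cap L)$ is unimodular, and it has a lattice $\Gamma$. Indeed, $\fg$ has a rational form whose rational rank equals the real rank. (See Prasad and Rapinchuk \cite{P-R}; for a complex group use the split form over $\mathbb Q(i)$.) For this form a conjugate of $Q$ is rational, and its integral points give a lattice in $Q^1$ by Borel and Harish-Chandra \cite{B-HC}.

For a nonnegative bi-$K$-invariant function $f$, the Abel transform
$$\mathcal Af(w)=e^{\rho(w)}\int_Nf(\exp(w)x)\,dx,\qquad w\in\fa,$$
is $W$-invariant. We have $\int_{Q^1}f=\int_{\fa^L}e^{-\rho(w)}\mathcal Af(w)\,dw$, and $\rho=\rho_L$ on $\fa^L$. Changing variables by the long element $w_L$ of the Weyl group of $L$, we obtain
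\begin{equation}\label{abel}
\int_{Q^1}f_n=\int_{\fa^L}e^{\rho_L(w)}\,\mathcal Af_n(w)\,dw.
\end{equation}

We need two estimates for $\mathcal Af_n$. If $w$ is the antidominant element of $Wv$, then the $x\in N$ for which $\exp(nw)x\exp(-nw)$ lies in the unit ball form a set of volume $\gg e^{2n\rho(v)}$. Since $\rho(w)=-\rho(v)$, this gives
\begin{equation}\label{vertex}
\mathcal Af_n(nw)\gg e^{n\rho(v)}\qquad\text{for all }w\in Wv.
\end{equation}
Next, let $p_\beta$ be the orthogonal projection of $\fa$ onto $\ker\beta$. We claim that
\begin{equation}\label{pinch}
\mathcal Af_n(p_\beta w)\gg\mathcal Af_n(w)\qquad\text{for all }w\in\fa\text{ and }\beta\in\Sigma.
\end{equation}
By $W$-invariance we may take $\beta$ simple. Let $G_\beta$ be the rank one group generated by $U_{\pm\beta}$, and write $N=U_\beta N'$, where $N'$ contains the other positive root groups. For $g\in G_\beta$ set $F(g)=\int_{N'}f_n(\exp(p_\beta w)gx')\,dx'$. This function is bi-invariant under $K\cap G_\beta$, and it changes by a bounded factor under bounded left translations. Let $t=\beta(w)$, $b_t=\exp(w-p_\beta w)$, and $c=\frac12\dim\fg_\beta+\dim\fg_{2\beta}$. Then
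$$\mathcal Af_n(w)=e^{\rho(p_\beta w)}\,e^{ct}\int_{U_\beta}F(b_tx)\,dx.$$
Write $x=\exp(X+Z)$ with $X\in\fg_\beta$ and $Z\in\fg_{2\beta}$, and let $d\ge0$ be the value of $\beta$ on the Cartan projection of $b_tx$ in $G_\beta$. For suitable Euclidean norms, the distance formula in rank one reads
$$\cosh^2d=(\cosh t+e^t|X|^2)^2+e^{2t}|Z|^2.$$
So for $k\ge0$ the set where $k\le d<k+1$ has volume $\ll e^{c(k-t)}$, and when $t=0$ it has volume $\gg e^{ck}$. If $F_k$ is the value of $F$ at $d=k$, it follows that
$$e^{ct}\int_{U_\beta}F(b_tx)\,dx\ll\sum_{k\ge0}F_ke^{ck}\ll\int_{U_\beta}F(x)\,dx.$$
This proves \eqref{pinch}.

Assume now that $-v\in Wv$. The maximum of $\rho_L$ on $Wv$ is $\rho_L^+(v)$. The points where it is attained are those which lie in a common closed chamber with $\rho_L$. They form one orbit under the stabilizer of $\rho_L$ in $W$, which is generated by the reflections in the roots orthogonal to $\rho_L$. Let $w_*$ be the barycenter of this orbit. Then $\rho_L(w_*)=\rho_L^+(v)$. The map $-w_L$ preserves $Wv$ and fixes $\rho_L$, so it fixes $w_*$. Since it acts by $-1$ on the orthogonal complement of $\fa^L$, we have $w_*\in\fa^L$.

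Start at a point of the orbit, and apply cyclically the projections $p_\beta$ with $\beta$ orthogonal to $\rho_L$. The resulting sequence converges to $w_*$. Thus for each $\varepsilon>0$, by \eqref{vertex} and a fixed number of applications of \eqref{pinch}, there is a point $w$ within $\varepsilon$ of $w_*$ with $\mathcal Af_n(nw)\gg_\varepsilon e^{n\rho(v)}$. By \eqref{lip}, the function $\log\mathcal Af_n$ is Lipschitz with constant $R+\|\rho\|$. Hence $\mathcal Af_n\ge e^{n\rho(v)-o(n)}$ on the unit ball about $nw_*$. Inserting this in \eqref{abel} and applying Lemma~\ref{lemlattice}, we conclude that
\begin{equation}\label{parlower}
\psi_\Gamma(v)\ge(\rho+\rho_L^+)(v)\qquad\text{if }-v\in Wv.
\end{equation}

By the Borel density theorem, the groups in \eqref{redlower} and \eqref{parlower} are not lattices in $G$. By Selberg's lemma we may take them to be torsion-free. In view of Proposition~\ref{propPsi} and Theorem~\ref{th1}, we have proved the following.

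\begin{theorem}\label{th2}
Let $v\in\fa^+$ be nonzero, with $-v\in Wv$. Then $G$ has a torsion-free discrete subgroup $\Gamma$, not a lattice, such that $\psi_\Gamma(v)=\Psi(v)$.
\end{theorem}

For torsion-free $\Gamma$, let $\lambda_0(\Gamma)$ be the bottom of the $L^2$-spectrum of the Laplacian on $\Gamma\backslash G/K$. Wolf and Zhang \cite{W-Z} have shown that
$$\lambda_0(\Gamma)=\|\rho\|^2-\max\Big(0,\ \max_{\|v\|=1}(\psi_\Gamma-\rho)(v)\Big)^2.$$
We can therefore determine both of the classical gaps, with no condition on the root system.

\begin{theorem}\label{th3}
As $\Gamma$ runs over the discrete subgroups of $G$ which are not lattices, torsion-free in the second formula, and $v$ runs over the unit vectors in $\fa^+$, we have
$$\max_\Gamma\delta_\Gamma=\max_v\Psi(v),\qquad\qquad
\min_\Gamma\lambda_0(\Gamma)=\|\rho\|^2-\Big(\max_v\,(\Psi-\rho)(v)\Big)^2.$$
\end{theorem}

\begin{proof}
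Theorem~\ref{th1} gives one inequality in each formula. For the other, choose a linear form in Proposition~\ref{propPsi} which realizes the maximum over $v$. If it is $2\rho_H^+$, apply \eqref{redlower}. If it is $\rho+\rho_L^+$, the maximum is attained in the direction of $\rho+\rho_L^+$ for the first formula, and of $\rho_L^+$ for the second. The vectors $\rho$ and $\rho_L^+$ are dominant and conjugate to their negatives, so they are fixed by the opposition involution. The same is then true of their sum, and \eqref{parlower} applies.
\end{proof}

\section{The Case of $E_8$}

For a given group, Proposition~\ref{propPsi} reduces the computation of $\Psi$ to a finite comparison. Both kinds of subgroup are needed in general. For instance, for $SO(n,2)$ with $n>4$ and $v=(1,1)$, the subgroup $SO(n-1,2)$ gives $2\rho(v)-2$, while the parabolic subgroups give at most $2\rho(v)-\frac n2$. In this section we carry out the comparison for the split real group of type $E_8$. We number the simple roots $\alpha_i$ and the fundamental weights $\omega_i$ as in Bourbaki, and we give the roots squared length $2$.

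\begin{proposition}\label{propE8}
For the split group of type $E_8$ we have $\Psi=2\rho-2\omega_4+\frac12\alpha_4$ on $\fa^+$.
\end{proposition}

By Theorem~\ref{th2} this bound is attained in every direction. At the highest coroot a lattice has growth $58$, and every other discrete subgroup has growth at most $46$. In that direction a strongly orthogonal system gives no better than $56$, and $2\rho-\omega_4$ equals $52$. Also, $\|\rho\|^2=620$, $\langle\rho,\omega_4\rangle=135$ and $\|\omega_4\|^2=30$. So $\delta_\Gamma^2=2480$ for a lattice, while for all other groups Theorem~\ref{th3} gives the sharp bounds $\delta_\Gamma^2\le3041/2$ and $\lambda_0(\Gamma)\ge841/2$.

\begin{proof}
If $H\supset A$ is reductive, then $2\rho_H^+$ is the dominant neutral element of the orbit of a regular nilpotent element $e$ of $\fh$. Its pairing with a dominant weight is the largest $k$ such that $e^k\ne0$ in the representation with that highest weight. Hence it can only decrease on $\fa^+$ when we pass to an orbit in the closure.

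We use the tables of orbits and closures in \cite{Ca}, Sections 13.1 and 13.4. The orbits which come from proper Levi subgroups all lie in the closure of the orbit $E_7$, whose weighted diagram is $(2,1,1,0,1,2,2,2)$. Since $\alpha_4=2\omega_4-\omega_2-\omega_3-\omega_5$, the largest of the forms $\rho_L^+$ is $\rho-2\omega_4+\frac12\alpha_4$.

The maximal closed subsystems are $E_7+A_1$, $D_8$, $A_8$, $E_6+A_2$ and $2A_4$. They give the orbits $E_8(a_3)$, $E_8(a_4)$, $E_8(a_6)$, $E_8(b_5)$ and $E_8(a_7)$. These all lie in the closure of the first, whose diagram is $(2,0,0,2,0,2,2,2)$. So the largest of the forms $2\rho_H^+$ is $2\rho-4\omega_4+2\alpha_4$. This is smaller than $2\rho-2\omega_4+\frac12\alpha_4$, because $2\omega_4-\frac32\alpha_4$ is a positive combination of simple roots. The result now follows from Proposition~\ref{propPsi}.
\end{proof}

\end{document}
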